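# Automatic continuity beyond topometric groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We remove the invariance hypothesis from the automatic continuity theorem of Ben Yaacov, Berenstein and Melleray, and replace ample generics by a weaker local condition. We then prove automatic continuity for the group of non-singular transformations, for the automorphism group of the hyperfinite II₁ factor, and for the automorphism group of the Cuntz algebra $\mathcal O_2$. This answers a question of Le Maître and two questions of Sabok.

## 1. Introduction

A topological group has *automatic continuity* if every homomorphism from it to a separable topological group is continuous.

### Previous results

A *Polish topometric group* $(G,\tau,\partial)$ is a Polish group with a bi-invariant, lower semicontinuous metric $\partial$ refining $\tau$. It has *ample generics* if each $G^n$ contains a diagonal conjugacy class whose $\partial$-closure is comeagre. The main theorem of Ben Yaacov, Berenstein and Melleray [BBM] says that, for such a group, every $\partial$-continuous homomorphism to a separable group is $\tau$-continuous. They deduced automatic continuity for the group of measure-preserving transformations of $[0,1]$. The theory was developed further in [BM1, BM2].

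Automatic continuity was then proved for $U(\ell^2)$ by Tsankov [T], for the isometry group of the Urysohn space by Sabok [S], and for the group of transformations preserving Lebesgue measure on $\mathbb R$ by Le Maître [LM]. Sabok's general criterion for homogeneous metric structures was simplified by Malicki [M] and by Rosendal and Suarez [RSu].

To my knowledge, the following questions have remained open.

* Does the group $\mathrm{Aut}^*(X,\mu)$ of non-singular transformations of a standard atomless probability space have automatic continuity? Le Maître [LM] asked this, noted that Sabok's framework does not apply, and proved the weaker statement that the Polish group topology is unique.
* Do $\mathrm{Aut}(\mathcal O_2)$ and $\mathrm{Aut}(R)$, where $R$ is the hyperfinite II₁ factor, have automatic continuity? These are Questions 11.1 and 11.2 of [S].

The closest operator-algebraic results concern unitary groups. They require the target to have a basis of conjugation-invariant identity neighbourhoods (Dowerk and Thom [DT], Chand and Robert [CR]).

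### New results

For $f\in G$ and $x\in G^n$, write $f\cdot x=(fx_1f^{-1},\dots,fx_nf^{-1})$. For $Z\subseteq G^n$ and $E\subseteq G$, write
$$ZE=\{(z_1e_1,\dots,z_ne_n):z\in Z,\ e_i\in E\}.$$
Unqualified topological terms refer to $\tau$.

**Definition.** An *admissible refinement* of a Polish group $(G,\tau)$ is a completely metrisable group topology $\sigma\supseteq\tau$ such that the map
$$(G,\tau)\times(G,\sigma)\to(G,\sigma),\qquad (f,e)\mapsto fef^{-1},$$
is continuous at $(1,1)$.

It has *approximate amalgamation* if the following holds. For every $n$, every nonempty open $U\subseteq G^n$, and all identity neighbourhoods $V$ for $\tau$ and $E$ for $\sigma$, there is a nonempty open $U'\subseteq U$ such that
$$(V\cdot O_1)E\cap O_2\neq\emptyset\qquad\text{for all nonempty open }O_1,O_2\subseteq U'.$$

**Theorem A.** *Let $\sigma$ be an admissible refinement of a Polish group $(G,\tau)$ with approximate amalgamation. Let $H$ be a topological group that is covered by fewer than $2^{\aleph_0}$ left translates of each identity neighbourhood, for example a separable group. Then every $\sigma$-continuous homomorphism $G\to H$ is $\tau$-continuous.*

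Theorem A contains the theorem of [BBM] (Proposition 2.3). It is strictly stronger: it applies to $\mathrm{Aut}^*(X,\mu)$, which has no topometric structure with ample generics (Propositions 4.2 and 4.3).

**Theorem B.** *The following groups, with their usual Polish topologies, have automatic continuity:*

1. *$\mathrm{Aut}^*(X,\mu)$;*
2. *$\mathrm{Aut}(D)$ for every purely infinite strongly self-absorbing C\*-algebra $D$, in particular for $\mathcal O_2$ and $\mathcal O_\infty$;*
3. *$\mathrm{Aut}(R)$;*
4. *the linear isometry group of real or complex $L^p[0,1]$, for $1\le p<\infty$, $p\ne2$.*

Part 2 uses the following theorem, which extends Tsankov's result on the norm topology of $U(\ell^2)$.

**Theorem C.** *The unitary group of every unital properly infinite C\*-algebra has automatic continuity in the norm topology.*

### Conventions

A set $W\subseteq G$ is *countably syndetic* if countably many left translates of it cover $G$. The preimage of an identity neighbourhood under a homomorphism to a separable group is countably syndetic. So, as in [RSo], automatic continuity follows if there is a $k$ such that $W^k$ is an identity neighbourhood for every symmetric countably syndetic $W\ni1$.

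We write $[x,y]=xyx^{-1}y^{-1}$. For the theorems of Pettis, Kuratowski–Ulam and Mycielski, see [K].

## 2. Proof of Theorem A

Approximate amalgamation is modelled on the criteria for generic orbits in [KR, BM2]. The tree construction below adapts those of [KR, BBM].

Call $x\in G^n$ *generic* if $\overline{(V\cdot x)E}$ is a neighbourhood of $x$ for all identity neighbourhoods $V$ for $\tau$ and $E$ for $\sigma$. Conjugates of generic tuples are generic.

**Lemma 2.1.** *The generic tuples are comeagre in $G^n$.*

*Proof.* Fix $V,E$, and let $U'$ be as in the definition. For nonempty open $O\subseteq U'$, the set of $x\in U'$ with $(V\cdot x)E\cap O\ne\emptyset$ is open and dense in $U'$. Letting $O$ run through a countable base, we get $U'\subseteq\overline{(V\cdot x)E}$ for comeagrely many $x\in U'$. The sets $U'$ have dense union, and countably many pairs $(V,E)$ suffice. ∎

**Lemma 2.2.** *Let $x$ be generic and let $V,E$ be given. For every generic $x'$ sufficiently close to $x$, there is $f\in V$ with $f\cdot x\in x'E$.*

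*Proof.* Fix a complete metric on $P=(G,\tau)\times(G,\sigma)^n$. For generic $z$, define a continuous map $\pi_z:P\to G^n$ by $\pi_z(f,e)=(f\cdot z)e$. For open $Q\subseteq P$, put $I_z(Q)=\operatorname{Int}\overline{\pi_z(Q)}$. Since every $f\cdot z$ is generic and right translations are homeomorphisms, $\pi_z(Q)$ is a dense subset of $I_z(Q)$.

By admissibility, choose an open neighbourhood $Q$ of the identity of $P$ such that
$$f'^{-1}f\in V\quad\text{and}\quad f'^{-1}\cdot(e'e^{-1})\in E\times\dots\times E\qquad\text{for }(f,e),(f',e')\in Q.$$
Let $x'\in I_x(Q)$ be generic. Call a pair of open sets $(Q_1,Q_2)$ *linked* if $I_x(Q_1)\cap I_{x'}(Q_2)\ne\emptyset$. The pair $(Q,Q)$ is linked.

If $(Q_1,Q_2)$ is linked, the intersection contains $\pi_x(p)$ for some $p\in Q_1$. The pair remains linked when $Q_1$ is replaced by any open neighbourhood of $p$. The same applies to $Q_2$. Shrink the two sets alternately, with nested closures and diameters tending to zero. By continuity, the two limit points $(f,e),(f',e')\in Q$ satisfy $(f\cdot x)e=(f'\cdot x')e'$. Hence
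$$(f'^{-1}f)\cdot x=x'\,\bigl(f'^{-1}\cdot(e'e^{-1})\bigr)\in x'E.\qquad∎$$

*Proof of Theorem A.* Let $W$ be the preimage of a symmetric identity neighbourhood of $H$. It is a symmetric $\sigma$-neighbourhood of $1$, and fewer than $2^{\aleph_0}$ left translates of it cover $G$. It suffices to show that $W^{14}$ is a $\tau$-neighbourhood of $1$.

The set $A=W^2$ is nonmeagre. Otherwise Mycielski's theorem gives a Cantor set of which no two points lie in the same left translate of $W$. Choose a nonempty open $O$ such that $A$ is nonmeagre in every nonempty open subset of $O$. If $W^7$ is comeagre in $O$, Pettis' theorem finishes the proof. So suppose that $B=O\setminus W^7$ is nonmeagre.

Let $D_n$ be the set of generic $z\in G^n$ such that, for every $k$,
$$\forall^*y_1\cdots\forall^*y_k\quad (z,y_1,\dots,y_k)\text{ is generic},$$
where $\forall^*$ means "for comeagrely many". By Lemma 2.1 and Kuratowski–Ulam, $D_0$ contains the empty tuple. If $z\in D_n$, then $(z,y)\in D_{n+1}$ for comeagrely many $y$. Choosing first $b\in B$, and then $a\in A$ close to $b$, we obtain from Lemma 2.2:

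> (∗) Given $z\in D_n$ and $V,E$, there are $a\in A$, $b\in B$ and $f\in V$ with $(z,a),(z,b)\in D_{n+1}$ and $f\cdot(z,b)\in(z,a)E$.

Fix a complete metric $d$ on $(G,\tau)\times(G,\sigma)$. By admissibility, choose $\varepsilon>0$ such that $F^{-1}q^{-1}q'F\in W$ whenever $(F,q)$ and $(F',q')$ are at distance at most $\varepsilon$ from $(1,1)$.

We construct $z_t\in D_{|t|}$ and $h_t\in G$ for finite binary words $t$, starting with the empty tuple and $h_\emptyset=1$. Apply (∗) to $z_t$, with $V,E$ specified below, to get $a_t,b_t,f_t$. Put
$$z_{t0}=(z_t,a_t),\quad z_{t1}=(z_t,b_t),\quad h_{t0}=h_t,\quad h_{t1}=h_tf_t.$$
For $s\subseteq t$, put $F_{s,t}=h_s^{-1}h_t$. Put $q_{s,s}=1$. For $s\subsetneq t$, put $q_{s,t}=a_s^{-1}(F_{s,t}\cdot c)$, where $c$ is entry number $|s|+1$ of $z_t$.

Passing from $t$ to $t0$ does not change the pair $(F_{s,t},q_{s,t})$. Passing to $t1$ changes it to
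$$\bigl(F_{s,t}f_t,\ q_{s,t}(F_{s,t}\cdot e)\bigr)\qquad\text{for some }e\in E.$$
We can therefore choose $V,E$ so that this pair moves by less than $2^{-|t|-1}\varepsilon$ for each of the finitely many $s\subseteq t$.

Along each branch $\xi\supset s$, the pairs converge to a pair $(F_{s,\xi},q_{s,\xi})$ within $\varepsilon$ of $(1,1)$. In particular $h_\xi=\lim h_{\xi|k}$ exists, and $F_{s,\xi}=h_s^{-1}h_\xi$.

There are distinct branches $\xi,\eta$ such that $h_\xi$ and $h_\eta$ lie in the same left translate of $W$. Say $\xi\supset s0$ and $\eta\supset s1$. Then
$$F_{s,\xi}\cdot a_s=a_sq_{s,\xi},\qquad F_{s,\eta}\cdot b_s=a_sq_{s,\eta},$$
and so
$$(h_\xi^{-1}h_\eta)\cdot b_s=a_s\,F_{s,\xi}^{-1}q_{s,\xi}^{-1}q_{s,\eta}F_{s,\xi}\in W^3.$$
Since $h_\xi^{-1}h_\eta\in W^2$, we get $b_s\in W^7$, a contradiction. ∎

**Proposition 2.3.** *If $(G,\tau,\partial)$ is a Polish topometric group with ample generics, then the topology of $\partial$ is admissible and has approximate amalgamation.*

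*Proof.* A $\partial$-Cauchy sequence is Cauchy for both the left and the right uniformity of $\tau$, so it $\tau$-converges. By lower semicontinuity it $\partial$-converges. Admissibility now follows from invariance.

Given $U,V,E$, choose an identity neighbourhood $V_0$ with $V_0V_0^{-1}\subseteq V$, and a $\partial$-ball $E_0$ about $1$ with $E_0^2\subseteq E$. Choose $x$ with $(G\cdot x)E_0$ comeagre. Countably many right translates of $V_0$ cover $G$. Hence, for some conjugate $z$ of $x$, the set $(V_0\cdot z)E_0$ is dense in a nonempty open $U'\subseteq U$.

Given $O_1,O_2\subseteq U'$, pick $(f_i\cdot z)e_i\in O_i$ in this set. Conjugating the first point by $f_2f_1^{-1}\in V$ gives the second, up to right multiplication by elements of $E_0^2$. ∎

## 3. Elements of small support

The arguments of this section follow Rosendal and Solecki [RSo] and Kittrell and Tsankov [KT].

**Lemma 3.1.** *Let $W\subseteq G$ be symmetric and countably syndetic. Let $K\le G$, let $\rho_j:K\to G_j$ ($j\ge1$) be homomorphisms, and let $1\in S_j\subseteq G_j$. Suppose every element of $\prod S_j$ equals $(\rho_j(k))_j$ for some $k\in K$. Then $S_j\subseteq\rho_j(K\cap W^2)$ for some $j$.*

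*Proof.* Write $G=\bigcup g_jW$. For some $j$ we have $S_j\subseteq\rho_j(K\cap g_jW)$. Otherwise, choosing a counterexample in each coordinate gives an element of $K$ outside every $g_jW$. If $k,k_0\in K\cap g_jW$ map to $x$ and $1$ respectively, then $k_0^{-1}k\in K\cap W^2$ maps to $x$. ∎

Now let $G$ be one of the following groups:

* the unitary group of a II₁ factor;
* $L^0(X,C)\rtimes\mathrm{Aut}^*(X,\mu)$, where $C$ is $\{1\}$, $\{\pm1\}$ or $\mathbb T$.

For a projection or measurable set $p$, let $|p|$ be its trace or measure. Let $G_p$ consist of the elements equal to the identity off $p$. The support of $u$ is the least $p$ with $u\in G_p$.

Every element of $G$ is a product of at most $32$ commutators. For a factor, every unitary is a product of $32$ symmetries of trace zero (Broise; see [DT, Corollary 3.2]), and such a symmetry is a commutator in a copy of $M_4(\mathbb C)$.

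In the second case, every non-singular transformation is a product of three involutions [Ry]. An involution is a product of two conjugate involutions with disjoint supports, and so is a commutator. Finally, suppose $u\in L^0(X,C)$ is supported on a set $A$ with non-null complement. Choose $T$ such that the sets $T^kA$ are pairwise disjoint. Then $u=[h,T]$ with $h=\prod_{k\ge0}T^kuT^{-k}$. Every element of $L^0(X,C)$ is a product of two such $u$.

The same bound holds in each $G_p$, which is a group of the same kind.

**Lemma 3.2.** *Let $\varphi$ be a homomorphism from $G$ to a separable group. Then $\varphi(u)\to1$ as $|\operatorname{supp}u|\to0$.*

*Proof.* Let $W\ni1$ be symmetric, with $G=\bigcup_{m\ge1}g_mW$. Split the unit into infinitely many nonzero pieces $p_j$, and apply Lemma 3.1 to $\prod G_{p_j}$. We obtain a piece $p$ such that every element of $G_p$ is the $p$-block of a block-diagonal element of $W^2$. Repeat inside $p$. This gives a nonzero $q\le p$ such that every element of $G_q$ is the $q$-block of an element of $W^2\cap G_p$.

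For $x,y\in G_q$, lift $x$ to $\tilde x$ by the first statement and $y$ to $\tilde y$ by the second. Then $[x,y]=[\tilde x,\tilde y]\in W^8$. Thus $G_q\subseteq W^{256}$.

It suffices to show that $W^{258}$ contains every element of sufficiently small support. If not, choose $u_m\notin W^{258}$ with $|\operatorname{supp}(g_mu_mg_m^{-1})|<2^{-m}|q|$. The join $r$ of these supports satisfies $|r|<|q|$, so $S^{-1}G_rS\subseteq G_q$ for some $S\in G$. Write $S=g_mw$ with $w\in W$. Then $w^{-1}u_mw\in G_q$, so $u_m\in W^{258}$, a contradiction. ∎

## 4. Non-singular transformations

Let $G=\mathrm{Aut}^*(X,\mu)$ and write $T'=d(\mu\circ T)/d\mu$. The weak topology $\tau$ is the strong operator topology of the isometries $\xi\mapsto T'\,(\xi\circ T)$ of $L^1$.

Let $\sigma$ be the uniform topology, given by the left-invariant metric $\Delta(S,T)=\mu\{S\ne T\}$. It is a group topology refining $\tau$, and $\Delta(S,T)+\Delta(S^{-1},T^{-1})$ is a complete compatible metric. It is admissible because
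$$\Delta(fef^{-1},1)=\int_{\operatorname{supp}e}f'\,d\mu\le\Delta(e,1)+\|f'-1\|_1.\tag{1}$$
Put $E_\varepsilon=\{e:\Delta(e,1)<\varepsilon\}$. We need two constructions on $Y=[0,1]$ with Lebesgue measure.

**Extensions.** Let $Z$ be a standard probability space. Call $\tilde a\in\mathrm{Aut}^*(Y\times Z)$ an *extension* of $a\in\mathrm{Aut}^*(Y)$ if its first coordinate is $ay$ and $\tilde a'(y,z)=a'(y)$.

Choose measure-preserving isomorphisms $\kappa_j:Y\times Z\to Y$ that map $J\times Z$ onto $J$ for every dyadic interval $J$ of length $2^{-j}$. Then $\xi\circ\kappa_j\to\xi\otimes1$ for every $\xi\in L^1(Y)$. Consequently, for every extension,
$$\kappa_j\tilde a\kappa_j^{-1}\to a\quad\text{weakly}.\tag{2}$$

**A truncated Maharam extension.** Fix $\delta>0$. On $\hat Y=Y\times[0,1)$, with product measure $m$, define the extension
$$\hat a(y,t)=\bigl(ay,\ t+\delta^{-1}\log a'(y)\bmod1\bigr).$$
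The reduction modulo $1$ has an effect on a set $B$ of measure
$$w_\delta(a)=\int_Y\min(1,|\log a'|/\delta).$$
Let $m_\delta$ be the probability measure proportional to $e^{-\delta t}m$. Off $B$, the map $\hat a$ preserves $m_\delta$, so $m_\delta(\hat aB)=m_\delta(B)$. Redefine $\hat a$ on $B$ to get an $m_\delta$-preserving transformation $a^\delta$. Then
$$\Delta(a^\delta,\hat a)\le w_\delta(a).\tag{3}$$
The map $F(y,t)=\bigl(y,\frac{1-e^{-\delta t}}{1-e^{-\delta}}\bigr)$ sends $m_\delta$ to $m$ and satisfies $|\log F'|\le\delta$. Thus $a^\circ=Fa^\delta F^{-1}$ preserves $m$.

**Lemma 4.1.** *Let $U\subseteq G^n$ be nonempty and open, and let $V$ be an identity neighbourhood. One can identify $(X,\mu)$ with $P\times Y$, where $P$ is a finite probability space with positive weights, so that:*

* *$U$ contains a tuple $(\pi_i\times\mathrm{id})_i$, with each $\pi_i$ a permutation of $P$;*
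* *for some $\delta>0$, we have $\mathrm{id}\times f\in V$ whenever $|\log f'|\le2\delta$.*

*Proof.* Take $X=[0,1]$ and $(a_i)\in U$. Since $w_\delta(a_i)\to0$ as $\delta\to\infty$, (2) and (3) show that $U$ contains a tuple $(\kappa_ja_i^\delta\kappa_j^{-1})_i$. This tuple preserves a probability measure equivalent to $\mu$. It therefore has the form $(gS_ig^{-1})_i$, where the $S_i$ preserve $\mu$ and $g(t)=\int_0^t\rho$ with $\rho>0$ almost everywhere.

Replace $\rho$ by a sufficiently fine dyadic conditional expectation. The resulting maps converge to $g$ uniformly, and their derivatives converge in $L^1$, so they converge weakly. Also replace the $S_i$ by permutations of dyadic intervals, which are weakly dense among measure-preserving transformations. The tuple stays in $U$.

For large $k$, the images under $g$ of the dyadic intervals of length $2^{-k}$ form a partition $P$ into intervals. The tuple permutes these intervals by increasing affine maps. Affine coordinates give $X=P\times Y$ and the first assertion.

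As $k\to\infty$, the finitely many $L^1$ functions defining a basic neighbourhood inside $V$ are approximated by functions on $P$. On functions on $P$, the map $\mathrm{id}\times f$ acts as multiplication by $f'$. This gives the second assertion. ∎

**Proposition 4.2.** *The uniform topology has approximate amalgamation.*

*Proof.* Let $U$, $V$ and $E=E_{5\varepsilon}$ be given. We may assume that $\|f'-1\|_1<\varepsilon$ for all $f\in V$. Apply Lemma 4.1.

There is an open neighbourhood $U'\subseteq U$ of $(\pi_i\times\mathrm{id})_i$ with the following property. For every $\alpha\in U'$ and every $i$, there is a skew product $\check\alpha_i(p,y)=(\pi_ip,a_{i,p}y)$ with
$$\Delta(\alpha_i,\check\alpha_i)<\varepsilon,\qquad w_\delta(a_{i,p})<\varepsilon\quad(p\in P).$$
Indeed, as $\alpha_i\to\pi_i\times\mathrm{id}$, it maps all but an arbitrarily small part of the fibre over $p$ into the fibre over $\pi_ip$, with fibrewise derivative tending to $1$ in measure. Discard the exceptional part and a further small set of positive measure. The leftover parts of the domain and range fibres are then both non-null, so they can be matched non-singularly.

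Let $O_1,O_2\subseteq U'$ be nonempty and open. Choose $\alpha\in O_1$ and $\beta\in O_2$, with fibre maps $a_{i,p}$ and $b_{i,p}$. On $\hat Y\times\hat Y$, put $\theta(z,z')=(F^{-1}z',Fz)$. Then $|\log\theta'|\le2\delta$, and
$$\theta\,(a_{i,p}^\delta\times b_{i,p}^\circ)\,\theta^{-1}=b_{i,p}^\delta\times a_{i,p}^\circ.$$

Write $\hat Y\times\hat Y=Y\times Z$, using the first copy of $Y$, and take the maps $\kappa_j$ above. Let $x_i$ and $\bar x_i$ be the skew products over $\pi_i$ with respective fibre maps
$$\kappa_j(a_{i,p}^\delta\times b_{i,p}^\circ)\kappa_j^{-1}\qquad\text{and}\qquad\kappa_j(b_{i,p}^\delta\times a_{i,p}^\circ)\kappa_j^{-1}.$$
Then $f=\mathrm{id}\times\kappa_j\theta\kappa_j^{-1}$ belongs to $V$, and $f\cdot x=\bar x$.

Define $\tilde x_i$ like $x_i$, with $\hat a_{i,p}$ in place of $a_{i,p}^\delta$. Since $\hat a_{i,p}\times b_{i,p}^\circ$ is an extension of $a_{i,p}$, (2) gives $\tilde x_i\to\check\alpha_i$ as $j\to\infty$. Thus $y_i=\tilde x_i\check\alpha_i^{-1}\alpha_i$ tends to $\alpha_i$, and $\Delta(x_i,y_i)<2\varepsilon$ by (3).

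For large $j$ we therefore have $x=ye$, with $y\in O_1$ and $e_i\in E_{2\varepsilon}$. Likewise $\bar x=\bar y\bar e$, with $\bar y\in O_2$ and $\bar e_i\in E_{2\varepsilon}$. By (1),
$$\bar y=(f\cdot y)(f\cdot e)\bar e^{-1}\in(V\cdot O_1)E_{5\varepsilon}.\qquad∎$$

*Proof of Theorem B(1).* By Lemma 3.2, every homomorphism to a separable group is $\sigma$-continuous. Apply Proposition 4.2 and Theorem A. ∎

**Proposition 4.3.** *No topometric structure on $(G,\tau)$ has ample generics.*

*Proof.* Let $V_0=\{T:\|T'-1\|_1\le1\}$, a closed identity neighbourhood. If $T\ne1$, there is a non-null set $A$ disjoint from $TA$. After conjugating $T$, we may assume $\mu(A)>3/4$, and then $T\notin V_0$. So every bi-invariant metric refining $\tau$ is uniformly discrete. Ample generics would therefore give a comeagre conjugacy class, say that of $T$.

For infinite $I\subseteq\mathbb N$, consider the set of $S$ such that $1$ is a cluster point of the sequence $(S^{k!})_{k\in I}$. This is a conjugation-invariant $G_\delta$ set. It contains the elements of finite order, so it is dense by Lemma 4.1. Hence it contains $T$. As $I$ was arbitrary, $T^{k!}\to1$.

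On the other hand, the set of $S$ with $S^{k!}\notin V_0$ for infinitely many $k$ is also a dense $G_\delta$. To see density, identify $Y$ with the Gaussian line and let $\lambda_t$ be translation by $t$. The set contains every $\pi\times\lambda_t$ with $t\ne0$, and Lemma 4.1 applies. Thus it contains a conjugate of $T$, a contradiction. ∎

## 5. Self-absorbing algebras

Let $D$ be $R$ or a strongly self-absorbing C\*-algebra. Write $|\cdot|$ for the trace norm $\|\cdot\|_2$ in the first case and for the operator norm in the second. Give $\mathrm{Aut}(D)$ the topology of pointwise $|\cdot|$-convergence. We use three facts.

* There are isomorphisms $\kappa_j:D\otimes D\to D$ with $|\kappa_j(a\otimes1)-a|\to0$ for all $a$.
* The embeddings $a\mapsto a\otimes1$ and $a\mapsto1\otimes a$ are approximately unitarily equivalent.
* Inner automorphisms are dense.

For C\*-algebras, see [TW, Definition 1.3, Proposition 1.5 and Corollary 1.12]. For $R=\overline{\bigotimes}M_2$, the first fact follows by absorbing the second copy of $R$ into a tail of the tensor product. The other two follow because unital embeddings of a matrix algebra into a II₁ factor are unitarily conjugate.

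**Proposition 5.1.** *Let $\varphi$ be a homomorphism from $\mathrm{Aut}(D)$ to a separable group. If $\varphi\circ\mathrm{Ad}$ is $|\cdot|$-continuous on $U(D)$, then $\varphi$ is continuous.*

*Proof.* Put
$$\partial(\alpha,\beta)=\inf\bigl(\{1\}\cup\{|u-1|:\alpha=\mathrm{Ad}\,u\circ\beta\}\bigr).$$
This is a bi-invariant metric refining $\tau$, and it is complete because $U(D)$ is. So its topology is admissible. By hypothesis $\varphi$ is $\partial$-continuous. By Theorem A, it remains to check approximate amalgamation.

Let $U,V,E$ be given, and choose $(\mathrm{Ad}\,u_i)_i\in U$. Choose a finite set $\mathcal F\subseteq D$ containing the $u_i$, and $\delta>0$, such that $E$ contains the open $\partial$-ball of radius $2\delta$ and
$$V\supseteq\{\alpha:|\alpha(a)-a|<\delta\text{ for }a\in\mathcal F\}.$$
Choose a unitary $s\in D\otimes D$ such that $\theta=\mathrm{Ad}\,s\circ\mathrm{flip}$ satisfies $|\theta(a\otimes1)-a\otimes1|<\delta$ for $a\in\mathcal F$. Choose an open identity neighbourhood $V'$ with $|(\beta'\otimes\beta)(s)-s|<\delta$ for all $\beta,\beta'\in V'$. Put $U'=U\cap\prod_i(\mathrm{Ad}\,u_i)V'$.

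Given nonempty open $O_1,O_2\subseteq U'$, take $\alpha\in O_1$ and $\alpha'\in O_2$. Write $\alpha_i=\mathrm{Ad}\,u_i\circ\beta_i$ and $\alpha_i'=\mathrm{Ad}\,u_i\circ\beta_i'$. Then
$$\theta(\alpha_i\otimes\beta_i')\theta^{-1}=\mathrm{Ad}\,z_i\circ(\alpha_i'\otimes\beta_i),\qquad z_i=\theta(u_i\otimes1)\,s\,(\beta_i'\otimes\beta_i)(s^*)\,(u_i^*\otimes1),$$
and $|z_i-1|<2\delta$.

Transport this identity to $D$ by $\kappa_j$. As $j\to\infty$,
$$\kappa_j(\alpha_i\otimes\beta_i')\kappa_j^{-1}\to\alpha_i,\qquad\kappa_j(\alpha_i'\otimes\beta_i)\kappa_j^{-1}\to\alpha_i',$$
and eventually $\kappa_j\theta\kappa_j^{-1}\in V$. Hence $(V\cdot O_1)E$ meets $O_2$. ∎

## 6. Properly infinite algebras

A unital C\*-algebra is *properly infinite* if it contains two isometries with orthogonal ranges. It then contains infinitely many. We use a Banach-space form of van der Waerden's commutator argument for compact Lie groups, together with a commutator identity of the kind used by Pop [P].

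*Proof of Theorem C.* Let $W\ni1$ be symmetric and countably syndetic in $U(A)$. We show that $W^{480}$ is an identity neighbourhood.

Choose isometries $s_j$ with orthogonal range projections $p_j$, and put $G_j=U(p_jAp_j)+(1-p_j)$. Apply Lemma 3.1 to the group of products $\prod x_j$ with $x_j\in G_j$ and $\|x_j-1\|\to0$, taking $S_j=\{x\in G_j:\|x-1\|<1/j\}$. We obtain $j$ such that
$$[x,y]\in W^8\qquad\text{for }x\in S_j,\ y\in G_j\cap W^2.\tag{4}$$
Put $p=p_j$ and $B=pAp\cong A$, and write $\mathrm{ad}_k(b)=kb-bk$.

*Step 1.* Let $t_1,t_2$ be isometries of $B$ with orthogonal ranges. The map $\Phi(b)=\frac12(t_1bt_1^*+t_2bt_2^*)$ has norm $1/2$, so $\mathrm{id}-\Phi$ is onto $B$. Moreover,
$$b-\Phi(b)=\tfrac12\bigl(\mathrm{ad}_{t_1^*}(t_1b)+\mathrm{ad}_{t_2^*}(t_2b)\bigr).$$
Hence $B=\sum_{l=1}^4\mathrm{ad}_{k_l}(B)$, where the $k_l$ are the real and imaginary parts of $t_1,t_2$.

Surjectivity is an open condition on operators between Banach spaces. So for all small $t\neq0$, the elements $y_l=e^{itk_l}\in G_j$ satisfy $B=\sum_l(\mathrm{id}-\mathrm{Ad}\,y_l)(B)$.

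*Step 2.* Put $v=s_j(1-p)$, and let $k$ be $v+v^*$ or $i(v-v^*)$. Since $k^3=k$, the function $t\mapsto\mathrm{Ad}(e^{itk})$ is a trigonometric polynomial of degree at most $2$. Its values at any five distinct small $t$ span all its values and derivatives.

We thus obtain ten unitaries $w_r$, arbitrarily close to $1$, such that $\sum_rw_rBw_r^*$ contains $B$, $\mathrm{ad}_k(B)$ and $\mathrm{ad}_k^2(B)$ for both choices of $k$. The spaces $\mathrm{ad}_k(B)$ together span $Bv=pA(1-p)$ and $v^*B=(1-p)Ap$. The $(1-p)$-corner of $\mathrm{ad}_k^2(b)$ is $-2v^*bv$, and $v^*Bv=(1-p)A(1-p)$. Therefore $\sum_rw_rBw_r^*=A$.

*Step 3.* By Steps 1 and 2, the operator
$$L:B^{40}\to A,\qquad L((b_{rl}))=\sum_{r,l}w_r(b_{rl}-y_lb_{rl}y_l^*)w_r^*,$$
is onto. By the Baire category theorem, $W^2$ is dense near $1$ in $U(A)$, and $W^2\cap G_j$ is dense near $1$ in $G_j$. After a small perturbation we may therefore assume that $w_r\in W^2$ and $y_l\in W^2\cap G_j$, with $L$ still onto. Since $L$ preserves adjoints, it maps $B_{sa}^{40}$ onto $A_{sa}$.

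The smooth map
$$B_{sa}^{40}\to U(A),\qquad(b_{rl})\mapsto\prod_{r,l}w_r[e^{ib_{rl}},y_l]w_r^{-1},$$
has surjective derivative $iL$ at $0$. Graves' theorem says that a $C^1$ map of Banach manifolds is open at each point where its derivative is onto. So the image of every neighbourhood of $0$ is an identity neighbourhood. By (4), the image of a small one lies in $(W^{12})^{40}$. ∎

*Proof of Theorem B(2).* The algebra $D$ is unital and properly infinite. Combine Theorem C with Proposition 5.1. ∎

## 7. The hyperfinite factor

Section 6 does not apply to $R$, and we do not prove automatic continuity for $U(R)$ itself. Instead we use outer automorphisms to control the inner ones.

Let $N=\overline{\bigotimes}_{\mathbb N}M_2\cong R$. The group $S_\infty$ acts on $N$ by permuting the tensor factors. Let $\operatorname{rk}(x)$ be the trace of the range projection of $x$. We have $\operatorname{rk}(x^*)=\operatorname{rk}(x)$ and $\operatorname{rk}(axb)\le\operatorname{rk}(x)$, and rank is countably subadditive on $\|\cdot\|_2$-convergent series.

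The first lemma encodes an arbitrary rapidly decreasing sequence in a single element, up to errors of small rank.

**Lemma 7.1.** *There are constants $\eta_m>0$ with the following property. If $x_m\in N$ and $\|x_m\|_2\le\eta_m$, then there are $h\in N$ and $\gamma_m\to1$ in $S_\infty$ such that*
$$\operatorname{rk}\bigl(\gamma_m(h)-h-x_m\bigr)\to0.$$
*If all $x_m$ are self-adjoint elements of the diagonal subalgebra $L^\infty(\{0,1\}^{\mathbb N})$, then so is $h$.*

*Proof.* *Finite groups.* We use iterated wreath products, as in the Magnus embedding. Put $\Gamma_0=\{1\}$ and
$$\Gamma_k=(\mathbb Z/2^k)^{\{1,\dots,k\}\times\Gamma_{k-1}}\rtimes\Gamma_{k-1}.$$
Here $(a,g)(a',g')=(a+ga',gg')$ and $(ga)(i,f)=a(i,g^{-1}f)$. Define $\gamma_{m,k}\in\Gamma_k$ by
$$\gamma_{m,k}=1\quad(k<m),\qquad\gamma_{m,k}=(\delta_{(m,1)},\gamma_{m,k-1})\quad(k\ge m).$$
Put
$$\varepsilon_k=\frac{4^{-k}}{k|\Gamma_{k-1}|},\qquad\eta_k=2^{-k}\varepsilon_k.$$
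Choose $r_k$ such that a proportion at least $1-2^{-k}$ of the points of $\{0,1\}^{\Gamma_k\times\{1,\dots,r_k\}}$ have trivial $\Gamma_k$-stabiliser. This is possible because each nonidentity element fixes a proportion at most $2^{-r_k}$.

*Placing the groups.* Let $N_n$ be the algebra of the first $n$ tensor factors, and let $\mathbb E_n$ be the trace-preserving conditional expectation onto it. Choose $n_1<n_2<\cdots$ such that
$$n_{k+1}\ge n_k+r_k|\Gamma_k|,\qquad\|x_m-\mathbb E_{n_k}x_m\|_2\le\eta_{k+1}\quad(m\le k).$$
Identify the block $I_k=(n_k,n_k+r_k|\Gamma_k|]$ with $\Gamma_k\times\{1,\dots,r_k\}$. Let $\gamma_m$ act on each $I_k$ as left translation by $\gamma_{m,k}$, and trivially elsewhere. It fixes $\{1,\dots,n_m\}$ pointwise, so $\gamma_m\to1$.

Through its quotients, $\Gamma_{k-1}$ acts on $I_1,\dots,I_{k-1}$, and hence on $N_{n_k}$. On that algebra, $\gamma_m$ acts as $\gamma_{m,k-1}$.

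A transversal for the free orbits gives orthogonal diagonal projections $p_\omega$ ($\omega\in\Gamma_k$) in the algebra of the block $I_k$. They are permuted by left translation, commute with $N_{n_k}$, and have total trace at least $1-2^{-k}$.

*Decomposing the sequence.* Put $y_{m,m}=\mathbb E_{n_m}x_m$, and put $y_{m,k}=(\mathbb E_{n_k}-\mathbb E_{n_{k-1}})x_m$ for $k>m$. Then $x_m=\sum_{k\ge m}y_{m,k}$ and $\|y_{m,k}\|_2\le\eta_k$. Let
$$x_{m,k}=y_{m,k}\,1_{[0,\varepsilon_k]}(|y_{m,k}|)\in N_{n_k}.$$
Then $\|x_{m,k}\|\le\varepsilon_k$, and Chebyshev's inequality gives $\operatorname{rk}(y_{m,k}-x_{m,k})\le4^{-k}$.

*The element $h$.* Write $\bar a(i,f)\in\{0,\dots,2^k-1\}$ for the integer representing $a(i,f)$. Put
$$L_k(a)=-\sum_{i\le k}\ \sum_{f\in\Gamma_{k-1}}\bar a(i,f)\,f(x_{i,k}),\qquad h_k=\sum_{(a,g)\in\Gamma_k}L_k(a)\,p_{(a,g)}.$$
Then $\|h_k\|\le2^kk|\Gamma_{k-1}|\varepsilon_k=2^{-k}$, so $h=\sum_kh_k$ belongs to $N$.

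If $m>k$, then $\gamma_m(h_k)=h_k$. Let $m\le k$. We have $L_k(ga)=g(L_k(a))$ for $g\in\Gamma_{k-1}$. So, writing $b=\gamma_{m,k-1}a$, the coefficient of $p_{\gamma_{m,k}(a,g)}$ in $\gamma_m(h_k)-h_k$ is
$$L_k(b)-L_k(\delta_{(m,1)}+b).$$
This equals $x_{m,k}$ unless $\bar b(m,1)=2^k-1$, which happens for a proportion $2^{-k}$ of the pairs $(a,g)$. Hence $\operatorname{rk}(\gamma_m(h_k)-h_k-x_{m,k})\le2\cdot2^{-k}$. Summing over $k$ gives
$$\operatorname{rk}\bigl(\gamma_m(h)-h-x_m\bigr)\le\sum_{k\ge m}3\cdot2^{-k}\to0.$$
Every step preserves self-adjoint diagonal elements. ∎

The second lemma turns linear identities into group identities. The idea comes from the "linear combination of unitaries" and "oblivious amplitude amplification" techniques of quantum computing [CW, BCCKS].

**Lemma 7.2.** *Let $\mathcal A$ be a unital complex $*$-algebra, let $d>r$, and let $\mathcal K\le U(M_d(\mathcal A))$ contain the scalar unitary matrices. Let $v,w_1,\dots,w_r$ be unitaries of $\mathcal A$ with*
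$$v=\sum_ic_iw_i,\qquad c_i>0,\qquad c=\sum_ic_i>1.$$
*If $\operatorname{diag}(w_i,1,\dots,1)\in\mathcal K$ for all $i$, then $\operatorname{diag}(v,1,\dots,1,v^*)\in\mathcal K$.*

*Proof.* Let $e_1,\dots,e_d$ be the standard columns. Choose a real orthogonal matrix $O$, acting on the first $r$ coordinates, with first column $(\sqrt{c_i/c})_i$. Then
$$U=O^*\operatorname{diag}(w_1,\dots,w_r,1,\dots,1)\,O$$
belongs to $\mathcal K$, fixes $e_d$, and has upper left entry $v/c$.

Choose $\theta\in(0,\pi/2)$ with $\cos\theta=1/c$. The column $\xi=Ue_1v^*$ has the form
$$\xi=e_1\cos\theta+\zeta\sin\theta,\qquad\zeta^*\zeta=1,\qquad e_1^*\zeta=e_d^*\zeta=0.$$
With $J=(e_1\ \zeta)$, the formula $\iota(T)=JTJ^*+1-JJ^*$ defines a homomorphism $\iota:U(2)\to U(M_d(\mathcal A))$.

For $|\lambda|=1$, the group $\mathcal K$ contains $1+(\lambda-1)e_1e_1^*$. It also contains the conjugate of this element by $U$, which is $1+(\lambda-1)\xi\xi^*$. These are the images under $\iota$ of the circle subgroups attached to two distinct, non-orthogonal lines of $\mathbb C^2$. Those circles generate $U(2)$, since their Lie algebras generate $\mathfrak u(2)$. Thus $\iota(U(2))\subseteq\mathcal K$.

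In particular, some $Z\in\mathcal K$ sends $\xi$ to $e_1$ and fixes $e_d$. Then $Y=ZU$ satisfies $Ye_1=e_1v$ and $Ye_d=e_d$. Let $F=1-(e_1-e_d)(e_1-e_d)^*$ be the transposition of the first and last coordinates. Then $YFY^*=1-(e_1v-e_d)(e_1v-e_d)^*$, and so
$$YFY^*F=\operatorname{diag}(v,1,\dots,1,v^*).\qquad∎$$

*Proof of Theorem B(3).* Let $\varphi:\mathrm{Aut}(R)\to H$ be a homomorphism to a separable group, and put $\psi=\varphi\circ\mathrm{Ad}$. By Proposition 5.1, it suffices to show that $\psi$ is $\|\cdot\|_2$-continuous.

*Step 1. Write $R=M_d(N)$, with any $d\ge10$. If $v_m\to1$ in $U(N)$, then*
$$\psi(\operatorname{diag}(v_m,1,\dots,1,v_m^*))\to1.$$

It is enough to prove this along a subsequence of each subsequence. So assume $\|v_m-1\|_2\le\eta_m$.

Let $\mathcal G$ be the group of sequences $(u_m)$ in $U(R)$ for which there is a unitary $u$ with $\|u_m-u\|_2\to0$ and $\psi(u_m)\to\psi(u)$. It contains the constant sequences. By Lemma 3.2, it has the following saturation property: if $(u_m)\in\mathcal G$, and $u_m'$ are unitaries with $\operatorname{rk}(u_m-u_m')\to0$, then $(u_m')\in\mathcal G$.

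Let $\mathcal A$ be the quotient of $\ell^\infty(\mathbb N,N)$ by the $*$-ideal of sequences whose ranks tend to zero. Let $\mathcal K$ be the image of $\mathcal G$ in $U(M_d(\mathcal A))$.

Apply Lemma 7.1 to $x_m=v_m-1$, and write $h=\lambda(w_1+\dots+w_4)$ with $\lambda>0$ and $w_i\in U(N)$. In $\mathcal A$ we have
$$(v_m)_m=1+\lambda\sum_{i=1}^4(\gamma_m(w_i))_m+\lambda\sum_{i=1}^4(-w_i).$$
Since $S_\infty$ has automatic continuity [KR], we have $\varphi(\mathrm{id}_{M_d}\otimes\gamma_m)\to1$. The identity $\psi(\alpha(u))=\varphi(\alpha)\psi(u)\varphi(\alpha)^{-1}$ then shows that $(\operatorname{diag}(\gamma_m(w_i),1,\dots,1))_m\in\mathcal G$.

Lemma 7.2 therefore applies with $r=9$. By saturation, $(\operatorname{diag}(v_m,1,\dots,1,v_m^*))_m\in\mathcal G$. The $\|\cdot\|_2$-limit of this sequence is $1$, which proves Step 1.

*Step 2.* Let $\|u_m-1\|_2\to0$ in $U(R)$. Replace $u_m$ by $1$ on the spectral projection where $|u_m-1|>\|u_m-1\|_2^{1/2}$. The traces of these projections tend to zero. So by Lemma 3.2 we may assume that $\|u_m-1\|\to0$.

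Let $T$ be an identity neighbourhood of $H$. By Lemma 3.2, choose $d\ge10$ such that $\psi(z)\in T$ whenever the support of $z$ has trace at most $1/d$. Write $R=M_d(N)$. Choose a real basis $b_1,\dots,b_{d^2}$ of the Hermitian $d\times d$ matrices such that $b_{d^2}=e_{11}$ and all other $b_j$ are unitarily conjugate to $e_{11}-e_{dd}$.

The map
$$N_{sa}^{d^2}\to U(R),\qquad(a_j)\mapsto\prod_j\exp(i\,b_j\otimes a_j),$$
has invertible derivative at $0$ for the operator norms. By the inverse function theorem, for large $m$,
$$u_m=\prod_j\exp(i\,b_j\otimes a_{j,m}),\qquad\|a_{j,m}\|\to0.$$
By Step 1, the image under $\psi$ of each factor with $j<d^2$ tends to $1$. The image of the last factor lies in $T$. Hence $\psi(u_m)\in T^2$ for large $m$. ∎

## 8. Isometries of $L^p$

*Proof of Theorem B(4).* By the Banach–Lamperti theorem, the surjective linear isometries of $L^p$, $p\neq2$, are the maps
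$$\xi\mapsto u\,(T')^{1/p}(\xi\circ T),$$
with $T$ non-singular and $|u|=1$. So the group is $L^0(X,C)\rtimes\mathrm{Aut}^*(X,\mu)$, with $C=\{\pm1\}$ or $C=\mathbb T$.

Suppose a sequence of such isometries tends to the identity. Testing on the constant function and on indicator functions shows that $u_m\to1$ in measure and $T_m\to1$ weakly. Let $\varphi$ be a homomorphism to a separable group. By Theorem B(1), it remains to prove that $\varphi(u_m)\to1$.

In the real case, this is Lemma 3.2. In the complex case, take $X=\{0,1\}^{\mathbb N}$ and write $u_m=e^{ix_m}$, with $x_m$ real, $|x_m|\le\pi$ and $\|x_m\|_2\to0$. Passing to subsequences, we may apply Lemma 7.1. Then $u_m$ agrees with the commutator $\gamma_m(e^{ih})e^{-ih}$ outside a set of measure tending to zero. The images of these commutators tend to $1$, because $\varphi(\gamma_m)\to1$. Lemma 3.2 gives $\varphi(u_m)\to1$. ∎
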